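\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\HH}{{\mathbb H}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\an}{{\rm an}}
\newcommand{\red}{{\rm red}}

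\begin{document}

\title[Linear sections and the Ax--Katz bound]{Linear sections and the
Ax--Katz bound for Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an arbitrary closed subset of complex projective space $\P^n$.
We show that if the complement of $X$ in every linear subspace of dimension
$d$ has Hodge type $\ge1$, then $\P^n\setminus X$ has Hodge type
$\ge[n/d]$, and that Katz's bound holds for intersections of such sets.
No equations are involved. This extends the Ax--Katz bound on the Hodge type
to log canonical Fano subvarieties, to non-klt loci and to ideals with
syzygies of low degree. It gives the corresponding congruences over finite
fields in almost all characteristics.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that $X\subset\P^n$ is cut out over $\F_q$ by equations of degrees
$d_1\ge\dots\ge d_r$, and put
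\begin{equation}\label{kappa}
\kappa=\Big[\frac{n-d_2-\dots-d_r}{d_1}\Big].
\end{equation}
For $\kappa\ge1$, Ax \cite{Ax} and Katz \cite{Ka} sharpened the theorem of
Chevalley and Warning to
\begin{equation}\label{cong}
|X(\F_q)|\equiv|\P^n(\F_q)|\ \bmod q^\kappa,
\end{equation}
and Esnault and Katz \cite{EK} proved that $q^\kappa$ divides each eigenvalue
of Frobenius on the compactly supported $\ell$-adic cohomology of
$\P^n\setminus X$. Over $\C$ the counterpart of divisibility is a condition on
the Hodge filtration. A complex variety $V$ is said to have {\em Hodge type}
$\ge\kappa$ if
\begin{equation}\label{type}
F^\kappa H^i_c(V,\C)=H^i_c(V,\C)\quad\text{for all }i.
\end{equation}
That $\P^n\setminus X$ has Hodge type $\ge\kappa$ is due to Deligne \cite{De1}
for smooth complete intersections, to Deligne and Dimca \cite{DD} for
hypersurfaces, to Esnault \cite{E1} for complete intersections, and to Esnault,
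Nori and Srinivas \cite{ENS} in general; see \cite{EW} for a refinement.
In all these results both the bound and its proof come from the equations.
A variety which is far from being a complete intersection needs many
equations, and \eqref{kappa} then tends to say nothing.

The case $\kappa=1$, on the other hand, has a geometric explanation. Esnault
\cite{E2} deduced it for all smooth Fano varieties from a decomposition of the
diagonal. Bloch, Esnault and Levine \cite{BEL} constructed such a decomposition
for singular hypersurfaces of degree $d\le n$. They asked what should take its
place when $\kappa\ge2$, and what can be said for singular Fano varieties other
than hypersurfaces.

We show here that, for the Hodge type, the case $\kappa=1$ implies all the
others, provided one knows it for linear sections of a fixed dimension.
The implication holds for arbitrary closed subsets, and it gives exactly the
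exponent \eqref{kappa}. Thus it applies to Fano varieties whose equations are
unknown.

The mechanism is easiest to see for $X$ smooth and $\kappa=2$. A holomorphic
function $g$ is locally constant when $g(x_1)-g(x_0)$ vanishes near the diagonal
of $X\times X$, and $dg$ is the linear term of this difference. So the map from
$\C$ to the truncated de Rham complex factors as
\begin{equation}\label{sketch}
\C\longrightarrow\big(\sO_X\to\sO_{X\times X}|_{\rm diagonal}\big)
\longrightarrow\big(\sO_X\to\Omega^1_X\big),
\end{equation}
where the restriction means that we take germs. Now write $x_1=tx_0$ with $t$ a
diagonal matrix. Up to a modification along the coordinate hyperplanes, a
neighborhood of the diagonal becomes the family of the intersections
$X\cap t^{-1}X$ for $t$ near $1$. If these, and $X$, have the coherent cohomology
of a point, the middle complex cannot distinguish $X$ from $\P^n$. For a
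hypersurface of degree $d$ they are complete intersections of type $(d,d)$, which
are Fano precisely when $[n/d]\ge2$.

Let $1\le d\le n$. We say that a closed subset $X\subset\P^n_\C$ has
{\em Chevalley degree} $\le d$ if $\Lambda\setminus X$ has Hodge type $\ge1$
for every linear subspace $\Lambda$ of dimension $d$. By \cite[Theorem 1.2]{BEL}
it is enough that the diagonal of each $\Lambda\setminus X$ decomposes in the
sense of that paper. By \cite[Theorem 1.1]{BEL} this happens when $X$ is a
hypersurface of degree $d$.

\begin{thm}\label{thm:main}
Let $n\ge d_1\ge\dots\ge d_r\ge1$, and let $X_i\subset\P^n_\C$ be a closed subset
of Chevalley degree $\le d_i$, for $i=1,\dots,r$. Then the complements of
$X_1\cap\dots\cap X_r$ and of $X_1\cup\dots\cup X_r$ have Hodge type $\ge\kappa$,
with $\kappa$ as in \eqref{kappa}. In particular, the complement of a closed
subset of Chevalley degree $\le d$ has Hodge type $\ge[n/d]$.
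\end{thm}

There is no assumption on the dimensions, the singularities or the relative
position of the $X_i$. When they are hypersurfaces one recovers \cite{ENS}, and
smooth complete intersections show that the exponent cannot be improved
\cite{De1}.

The middle term of \eqref{sketch} is the beginning of the holomorphic
Alexander--Spanier complex. Its formal version is Grothendieck's
\v Cech--Alexander complex \cite{Gr}, which computes the cohomology of singular
varieties too, by a theorem of Bhatt \cite{Bh}. The proofs in \cite{DD} and
\cite{E1} control the Hodge filtration by powers of the ideal of $X$, and in our
generality the cohomology of these powers is not accessible. We use products of
{\em translates} of the ideal instead, which can be handled with Beilinson's
description \cite{Be} of the derived category of $\P^n$.

The hypothesis of Theorem \ref{thm:main} can be checked by vanishing theorems.
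We write $H$ for the hyperplane class.

\begin{thm}\label{thm:fano}
Let $1\le d\le n$. In each of the following cases $X\subset\P^n_\C$ has Chevalley
degree $\le d$, and hence $\P^n\setminus X$ has Hodge type $\ge[n/d]$.
\begin{enumerate}
\item $X$ is a normal subvariety of positive dimension, and
$-(K_X+B)-(n-d)H$ is ample for some log canonical pair $(X,B)$.
\item $X\ne\emptyset$ is the non-klt locus of $(\P^n,\Delta)$, where $\Delta$ is
an effective $\Q$-divisor of degree $<d+1$.
\item $X$ is the zero set of a proper homogeneous ideal whose minimal generators
and minimal syzygies, of all orders, have degree $\le d$.
\item $X$ is smooth and irreducible, and its section by a general $d$-plane is
non-empty, connected, and has no holomorphic forms of positive degree.
\end{enumerate}
\end{thm}

For example, a log canonical Fano variety $X\subsetneq\P^n$ with $-K_X=\iota H$
has a complement of Hodge type $\ge[n/(n+1-\iota)]$. For smooth $X$ there is also
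a bound which does not involve $n$ (Corollary \ref{cor:index}). Without a
condition on the singularities, the statement fails already for $\kappa=1$
(Example \ref{ex:nonlc}). The consequences over finite fields are as follows.

\begin{thm}\label{thm:count}
\begin{enumerate}
\item Let $A\subset\C$ be a finitely generated ring, and let $X\subset\P^n_A$ be
a closed subscheme such that $X_\C$ is supported on an intersection or a union as
in Theorem \ref{thm:main}, with $\kappa\ge1$. There is $0\ne f\in A$ such that
\eqref{cong} holds for every homomorphism $A[1/f]\to\F_q$. If $X_{\F_q}$ is
smooth, then $q^\kappa$ divides all eigenvalues of Frobenius on the compactly
supported $\ell$-adic cohomology of its complement.
\item For each $n$ there is a number $p_0(n)$ with the following property. If
$\F_q$ has characteristic $>p_0(n)$ and $X\subset\P^n_{\F_q}$ is defined by an
ideal as in Theorem \ref{thm:fano}(3), then \eqref{cong} holds with
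$\kappa=[n/d]$.
\end{enumerate}
\end{thm}

We end by saying what is not proved. The argument produces no algebraic cycles.
The generalized conjectures of Hodge and Bloch predict a decomposition of the
diagonal in codimension $\kappa$. This remains open even for smooth
hypersurfaces; see \cite{ELV} and \cite{Ot} for the smaller ranges in which it is
known. So the first question of \cite{BEL} is answered here for cohomology and not
for Chow groups. Moreover, Theorem \ref{thm:count} excludes some characteristics,
and for singular $X$ it concerns the number of points and not the individual
$\ell$-adic cohomology groups.

\section{The proof of Theorem \ref{thm:main}}

We work over $\C$. A complex of sheaves is called {\em acyclic} if all its
hypercohomology groups vanish. For a strict normal crossing divisor $D$ on a
smooth projective variety $Y$ we put
\[
\Omega^a_{Y,D}=\Omega^a_Y(\log D)(-D).
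\]
This is the sheaf of $a$-forms whose pull-back to every component of $D$ is zero.
If $j:V=Y\setminus D\to Y$ is the inclusion, then $\Omega^\bullet_{Y,D}$ resolves
$j_!\C$ in the analytic topology. Its stupid filtration induces the Hodge
filtration on $H^*_c(V,\C)$, and the spectral sequence degenerates at $E_1$
\cite{De2}. Therefore
\begin{equation}\label{trunc}
H^*_c(V,\C)\longrightarrow\HH^*(Y,\Omega^{<\kappa}_{Y,D})
\end{equation}
is surjective, and the following are equivalent: $V$ has Hodge type $\ge\kappa$;
the map \eqref{trunc} is zero; the sheaves $\Omega^a_{Y,D}$ are acyclic for
$a<\kappa$.

We first translate the hypothesis into a statement on coherent sheaves. Let
$\sW_d$ be the triangulated subcategory of $D^b_{\rm coh}(\P^n)$ generated by
$\sO(-1),\dots,\sO(-d)$.

\begin{lem}\label{lem:window}
For $1\le d\le n$ and $\sM\in D^b_{\rm coh}(\P^n)$ the following are equivalent.
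\begin{enumerate}
\item $\sM\in\sW_d$.
\item $\sM\otimes^L\sO_\Lambda$ is acyclic for every linear subspace $\Lambda$ of
dimension $\ge d$.
\item The same holds for the members of one flag
$\Lambda_d\subset\dots\subset\Lambda_n=\P^n$, where $\dim\Lambda_e=e$.
\item $\sM(-k)$ is acyclic for $0\le k\le n-d$.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3). Assume (3). The sequences
$0\to\sO_{\Lambda_e}(-1)\to\sO_{\Lambda_e}\to\sO_{\Lambda_{e-1}}\to0$ show by
induction on $k$ that $\sM(-k)\otimes^L\sO_{\Lambda_e}$ is acyclic for
$0\le k\le e-d$. The case $e=n$ is (4). Finally,
$\sO(-d),\dots,\sO(n-d)$ is a full exceptional collection \cite{Be}. So the right
orthogonal of $\sO,\dots,\sO(n-d)$ is $\sW_d$, and (4) implies (1).
\end{proof}

By a {\em resolution} of a closed subset $X\subsetneq\P^n$ we mean a projective
birational morphism $\pi:Y\to\P^n$, with $Y$ smooth, such that
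$D=\pi^{-1}(X)_\red$ is a strict normal crossing divisor. We do not require $\pi$
to be an isomorphism outside $X$.

\begin{lem}\label{lem:birat}
For any resolution of $X$, the sheaf $\sO_Y(-D)$ is acyclic if and only if
$\P^n\setminus X$ has Hodge type $\ge1$.
\end{lem}

\begin{proof}
If $\pi$ is an isomorphism outside $X$, this was recalled above. Any two
resolutions are dominated by a third which is a log resolution of both pairs. For
such a map $\sigma:(Y',D')\to(Y,D)$ and small $\varepsilon>0$ we have
$\lfloor(1-\varepsilon)\sigma^*D\rfloor=\sigma^*D-D'$. The pair
$(Y,(1-\varepsilon)D)$ is klt, so the local vanishing theorem
\cite[Theorem 9.4.1]{La} gives $R\sigma_*\omega_{Y'}(D')=\omega_Y(D)$. By Serre
duality the cohomology of $\sO_Y(-D)$ does not depend on the resolution.
\end{proof}

\begin{prop}\label{prop:window}
If $X\subsetneq\P^n$ has Chevalley degree $\le d$, then
$R\pi_*\sO_Y(-D)\in\sW_d$ for every resolution of $X$.
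\end{prop}

\begin{proof}
We claim that $\Lambda\setminus X$ has Hodge type $\ge1$ whenever
$\dim\Lambda\ge d$, and argue by induction on $\dim\Lambda$. Let $\dim\Lambda>d$
and $V=\Lambda\setminus X$. Choose a pencil of hyperplanes in $\Lambda$, let
$\tilde V$ be the blow-up of $V$ along the axis, and let $g:\tilde V\to\P^1$ be the
projection. Since $H^*_c(V)$ is a mixed Hodge substructure of $H^*_c(\tilde V)$, it
suffices to treat $\tilde V$. All fibers of $g$ have Hodge type $\ge1$, so by the
localization sequence we may remove finitely many of them. Over the remaining open
curve $C$, each $R^bg_!\Q$ underlies an admissible variation of mixed Hodge
structure $\sV$ with $F^1\sV=\sV$. The Leray spectral sequence
\[
H^a_c(C,R^bg_!\Q)\Longrightarrow H^{a+b}_c(g^{-1}(C),\Q)
\]
is one of mixed Hodge structures, and the Hodge filtration on the left is induced
by the subcomplexes $F^k\sV\to F^{k-1}\sV\otimes\Omega^1$ of a logarithmic
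extension of the de Rham complex of $\sV$ (\cite{SZ}, \cite{Sa}). For $k=1$ this
is the whole complex, and the claim follows.

Now take a general flag $\Lambda_d\subset\dots\subset\Lambda_n$. By Bertini's
theorem, $Y_e=\pi^{-1}(\Lambda_e)\to\Lambda_e$ is a resolution of
$X\cap\Lambda_e$ with divisor $D|_{Y_e}$, and $L\pi^*\sO_{\Lambda_e}=\sO_{Y_e}$.
By the projection formula, $R\pi_*\sO_Y(-D)\otimes^L\sO_{\Lambda_e}$ has the same
cohomology as $\sO_{Y_e}(-D)$. This is zero by the claim and Lemma
\ref{lem:birat}. We conclude by Lemma \ref{lem:window}.
\end{proof}

We come to the main construction. Let $X_1,\dots,X_r\subsetneq\P^n$ be as in
Theorem \ref{thm:main}, assume $\kappa\ge1$, and put
$U=\P^n\setminus\bigcup X_i$. Thus
\begin{equation}\label{ineq}
d_1+\dots+d_r+(\kappa-1)d_1\le n.
\end{equation}
Principalizing the product of the ideals of the $X_i$, we obtain a resolution
$\pi:Y\to\P^n$ of $\bigcup X_i$ which is an isomorphism over $U$ and is also a
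resolution of each $X_i$. Put $D_i=\pi^{-1}(X_i)_\red$ and $D=\bigcup D_i$.

Choose general homogeneous coordinates on $\P^n$, and let $T\cong\G_m^n$ be the
diagonal torus. It has finitely many orbits. By Kleiman's theorem \cite{Kl}, the
restriction of $\pi$ to each stratum of $(Y,D)$, including $Y$ itself, is
transversal to each orbit. This has two consequences. First, if $E$ is the
pull-back of the union of the coordinate hyperplanes, then $D+E$ is a strict
normal crossing divisor. Second, the morphism
\begin{equation}\label{act}
Y\times T\longrightarrow\P^n,\qquad(y,t)\longmapsto t\pi(y),
\end{equation}
is smooth, and $D\times T$ has strict normal crossings relative to it.

For a non-empty finite set $S$ let $T_S$ be the quotient of $T^S$ by the diagonal
copy of $T$, and put
\begin{equation}\label{YS}
Y_S=\big\{((y_s),(t_s))\in Y^S\times T_S\ \big|\
t_s\pi(y_s)\text{ is independent of }s\big\}.
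\end{equation}
(This is a logarithmic self-product of $Y$ along $E$; compare \cite{KS}.) It is
contravariant in $S$, and the projection $\tau_S:Y_S\to T_S$ is proper. If we
normalize $t_{s_0}=1$ for one $s_0\in S$, then $Y_S$ becomes the fiber product over
$\P^n$ of $Y$ and of $|S|-1$ copies of \eqref{act}. Hence $Y_S$ is smooth of
dimension $n|S|$. Moreover the pull-backs of $D$ by the projections
${\rm pr}_s:Y_S\to Y$ have no common component, and their sum has strict normal
crossings.

For $m\ge0$ we write $[m]=\{0,\dots,m\}$ and
\[
S(m)=\{1,\dots,r\}\times[m],\qquad W_m=Y_{S(m)},\qquad\tau_m=\tau_{S(m)}.
\]
For $\Sigma\subset S(m)$ we define a line bundle on $W_m$ and its weight by
\[
\sL_\Sigma=\sO\Big(-\sum_{(i,j)\in\Sigma}{\rm pr}_{ij}^*D_i\Big),\qquad
w(\Sigma)=\sum_{(i,j)\in\Sigma}d_i.
\]

\begin{lem}\label{lem:line}
If $\Sigma\ne\emptyset$ and $w(\Sigma)\le n$, then $R\tau_{m*}\sL_\Sigma=0$.
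\end{lem}

\begin{proof}
Write $S=S(m)$, normalize $t_{s_0}=1$, and put $P=\P^n\times T_S$. For $s\in S$
let $g_s$ be the automorphism $(x,t)\mapsto(t_sx,t)$ of $P$, and let
\[
\pi_s=g_s\circ(\pi\times{\rm id}):Y\times T_S\longrightarrow P.
\]
Then $W_m$ is the inverse image of the diagonal $P\subset P^S$ under
$\prod\pi_s$. All the varieties involved are smooth and $\dim W_m=\dim P$, so this
fiber square is Tor-independent. Let $\rho:W_m\to P$ be the projection. Base
change and the K\"unneth formula, together with $R\pi_*\sO_Y=\sO_{\P^n}$, give
\[
R\rho_*\sL_\Sigma\cong\bigotimes^L_{(i,j)\in\Sigma}
g_{ij*}\big(R\pi_*\sO_Y(-D_i)\boxtimes\sO_{T_S}\big).
\]
The action of $T$ lifts to $\sO(1)$, so $g_s$ preserves the isomorphism class of
each $\sO(-e)\boxtimes\sO_{T_S}$. By Proposition \ref{prop:window}, the factor with
index $(i,j)$ lies in the triangulated category generated by these sheaves for
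$1\le e\le d_i$. The tensor product therefore lies in the category generated by
them for $1\le e\le w(\Sigma)$. As $w(\Sigma)\le n$, they all have zero direct
image on $T_S$.
\end{proof}

Let $f_{ij}$ be a local equation of ${\rm pr}_{ij}^*D_i$. We consider the ideal
sheaf
\begin{equation}\label{ideal}
\sJ_m=\big(f_{1j_1}f_{2j_2}\cdots f_{rj_r}\ \big|\
0\le j_1\le j_2\le\dots\le j_r\le m\big)\subset\sO_{W_m}.
\end{equation}
Monomial ideals of this shape are known as letterplace ideals \cite{FGH}. It is
the ordering of the indices that produces Katz's exponent; without it we would
only obtain $[n/\sum d_i]$.

\begin{lem}\label{lem:ideal}
For $0\le m<\kappa$ one has $R\tau_{m*}\sJ_m=0$.
\end{lem}

\begin{proof}
For $0\le k\le r$ and $0\le l\le m$ let $J(k,l)$ be generated by the products
$f_{1j_1}\cdots f_{kj_k}$ with $j_1\le\dots\le j_k\le l$. Thus $J(0,l)=\sO$ and
$J(r,m)=\sJ_m$. Put $J(k,-1)=0$. For $k\ge1$ we have
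\[
J(k,l)=J(k,l-1)+f_{kl}J(k-1,l),\qquad J(k,l-1)\subset J(k-1,l).
\]
Locally the $f_{ij}$ are products of disjoint, possibly empty, sets of
coordinates. So $f_{kl}$ is not a zero divisor modulo $J(k,l-1)$, and we get an
exact sequence
\[
0\to f_{kl}J(k,l-1)\to J(k,l-1)\oplus f_{kl}J(k-1,l)\to J(k,l)\to0.
\]
Since $d_k\le d_1$, it follows by induction on $k+l$ that $J(k,l)$ belongs to the
triangulated category generated by the $\sL_\Sigma$ with
\[
\Sigma\subset\{1,\dots,k\}\times[l],\qquad w(\Sigma)\le d_1+\dots+d_k+ld_1,
\]
and with $\Sigma\ne\emptyset$ if $k\ge1$. For $(k,l)=(r,m)$ these weights are
$\le n$ by \eqref{ineq}, and Lemma \ref{lem:line} applies.
\end{proof}

From now on we use the analytic topology, and the restriction of a sheaf to a
closed subset is the topological one. Put
\[
Z_m=\tau_m^{-1}(1)=Y\times_{\P^n}\dots\times_{\P^n}Y,\qquad
\sG^m=\sJ_m^\an|_{Z_m}.
\]
As $\tau_m$ is proper, $H^b(Z_m,\sG^m)$ is the stalk at $1$ of
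$R^b\tau_{m*}\sJ_m^\an=(R^b\tau_{m*}\sJ_m)^\an$. So Lemma \ref{lem:ideal} gives
\begin{equation}\label{vanish}
H^*(Z_m,\sG^m)=0\quad\text{for }m<\kappa.
\end{equation}

An order preserving map $[m]\to[m']$ induces a morphism $W_{m'}\to W_m$, which
sends $Z_{m'}$ to $Z_m$ and pulls $\sJ_m$ back into $\sJ_{m'}$. Thus $\sG^\bullet$
is a sheaf on the simplicial space $Z_\bullet$, which lies over $\P^n$. The
diagonal embeddings $Y\subset Z_m$ are compatible with these maps. Hence the
sheaves $\sG^m|_Y$ form a complex on $Y$, whose differential $\delta$ is the
alternating sum of the pull-backs by the face maps. Put
\[
\Omega^a_{Y,D}(\log E)=\Omega^a_Y(\log(D+E))(-D).
\]

\begin{lem}\label{lem:forms}
There is a morphism of complexes
$\lambda:\sG^\bullet|_Y\to\Omega^\bullet_{Y,D}(\log E)$ which in degree $0$ is the
restriction of functions to the diagonal.
\end{lem}

\begin{proof}
The projection $S(m)\to[m]$ induces a morphism $Y_{[m]}\to W_m$, compatible with
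the face maps and with the diagonals. We first pull back by this morphism, and
obtain a germ $g$ of a function on $Y_{[m]}$ at a point of $Y$.

Since $T$ acts simply transitively on its open orbit, the part of $Y_{[m]}$ over
$Y^\circ=Y\setminus E$ is $(Y^\circ)^{m+1}$. Let $\theta_1,\dots,\theta_n$ be a
local frame of vector fields on $Y^\circ$, with dual frame
$\omega_1,\dots,\omega_n$, and let $\theta_a^{(j)}$ be $\theta_a$ acting on the
factor with index $j\in[m]$. On $Y^\circ$ we put
\begin{equation}\label{lambda}
\lambda(g)=\sum_{a_1,\dots,a_m}
\big(\theta^{(1)}_{a_1}\cdots\theta^{(m)}_{a_m}g\big)\big|_Y\
\omega_{a_1}\wedge\dots\wedge\omega_{a_m}.
\end{equation}
This depends only on a finite jet of $g$, and it sends $g_0(y_0)\cdots g_m(y_m)$ to
$g_0\,dg_1\wedge\dots\wedge dg_m$. Such products span all jets. It follows that
$\lambda$ is independent of the frame, commutes with pull-back to submanifolds,
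and satisfies $\lambda\delta=d\lambda$.

Next we show that $\lambda(g)$ extends with logarithmic poles across a point
$y\in E$. Choose affine coordinates $x_1,\dots,x_n$ on one of the standard charts
containing $\pi(y)$, numbered so that exactly $x_1,\dots,x_k$ vanish at $\pi(y)$.
By transversality, the functions $z_a=\pi^*x_a$ for $a\le k$ extend to local
coordinates $z_1,\dots,z_n$ at $y$. Normalize $t_0=1$ and write
$t_j^{-1}=(u_{j1},\dots,u_{jn})$. Near the diagonal point $y$, the equations of
$Y_{[m]}$ are
\[
x_a(\pi(y_j))=u_{ja}\,x_a(\pi(y_0)),\qquad1\le j\le m,\quad1\le a\le n.
\]
For $a>k$ they determine $u_{ja}$, and for $a\le k$ they determine $z_a(y_j)$. So
the functions
\[
z_a(y_0)\ \ (1\le a\le n),\qquad u_{ja}\ \ (a\le k),\qquad z_a(y_j)\ \ (a>k),
\]
with $1\le j\le m$, are local coordinates on $Y_{[m]}$. Take
$\theta_a=z_a\partial/\partial z_a$ for $a\le k$ and
$\theta_a=\partial/\partial z_a$ for $a>k$. For $j\ge1$ the field
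$\theta_a^{(j)}$ is then $u_{ja}\partial/\partial u_{ja}$ or
$\partial/\partial z_a(y_j)$, and so it is holomorphic on $Y_{[m]}$. The
$\omega_a$ form a frame of $\Omega^1_Y(\log E)$. Thus \eqref{lambda} is a section
of $\Omega^m_Y(\log E)$. The identity $\lambda\delta=d\lambda$ persists, because
$Y^\circ$ is dense.

Finally, let $D'$ be a component of $D$. It is contained in some $D_i$, and each
generator in \eqref{ideal} has a factor $f_{ij}$ with this $i$. So $g$ vanishes on
$(D'\cap Y^\circ)^{m+1}$, and the pull-back of $\lambda(g)$ to $D'$ is zero. This
means that $\lambda(g)$ is a section of $\Omega^m_{Y,D}(\log E)$.
\end{proof}

\begin{prop}\label{prop:zero}
The natural map
$H^*_c(U,\C)\to\HH^*(Y,\Omega^{<\kappa}_{Y,D}(\log E))$ is zero.
\end{prop}

\begin{proof}
For a sheaf $\sF$ on a space $Z$, let $C^\bullet(Z,\sF)$ be the complex of global
sections of its Godement resolution. It is functorial in the pair $(Z,\sF)$. Let
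$K$ be the total complex of
\[
C^\bullet(Z_0,\sG^0)\xrightarrow{\ \delta\ }C^\bullet(Z_1,\sG^1)
\xrightarrow{\ \delta\ }\dots\xrightarrow{\ \delta\ }
C^\bullet(Z_{\kappa-1},\sG^{\kappa-1}).
\]
By \eqref{vanish}, $K$ is exact.

Let $j:U\to\P^n$ be the inclusion. At the points of $Z_m$ over $U$ the ideal
$\sJ_m$ is the unit ideal. So the constant functions map the pull-back of $j_!\C$
to $\sG^m$, compatibly with the face maps. In particular we get a map
$C^\bullet(\P^n,j_!\C)\to C^\bullet(Z_0,\sG^0)$ whose composite with $\delta$ is
zero. With restriction to $Y$ and Lemma \ref{lem:forms} this yields morphisms of
complexes
\[
C^\bullet(\P^n,j_!\C)\longrightarrow K\longrightarrow
{\rm Tot}\,C^\bullet\big(Y,\Omega^{<\kappa}_{Y,D}(\log E)\big).
\]
The composite is induced by the inclusion $\pi^{-1}j_!\C\subset\sO_Y(-D)$, so on
cohomology it is the natural map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
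We treat the union first, by induction on $n$. We may assume that $\kappa\ge1$ and
that no $X_i$ is all of $\P^n$, and we keep the notation above. The number of
logarithmic poles along $E$ filters $\Omega^a_{Y,D}(\log E)/\Omega^a_{Y,D}$. By
taking residues, its graded pieces are identified with direct sums of sheaves
\begin{equation}\label{res}
\Omega^{a-c}_{E_\Lambda,\,D\cap E_\Lambda},\qquad E_\Lambda=\pi^{-1}(\Lambda),
\end{equation}
where $\Lambda$ is a coordinate subspace of codimension $c$, and $1\le c\le a$.

Let $a<\kappa$. Then \eqref{ineq} gives
\[
d_1+\dots+d_r+(\kappa-c-1)d_1\le n-c=\dim\Lambda,
\]
and $\kappa-c-1\ge0$. The sets $X_i\cap\Lambda\subset\Lambda$ have Chevalley degree
$\le d_i$ by definition. By induction,
$E_\Lambda\setminus D\cong U\cap\Lambda$ has Hodge type $\ge\kappa-c$. So the
sheaves \eqref{res} are acyclic, and
\[
\HH^*(Y,\Omega^{<\kappa}_{Y,D})\xrightarrow{\ \sim\ }
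\HH^*\big(Y,\Omega^{<\kappa}_{Y,D}(\log E)\big).
\]
By Proposition \ref{prop:zero} the map \eqref{trunc} is zero. Hence $U$ has Hodge
type $\ge\kappa$.

The complement of $\bigcap X_i$ is covered by the open sets $\P^n\setminus X_i$.
The inequality \eqref{ineq} remains true, with the same $\kappa$, when
$(d_1,\dots,d_r)$ is replaced by a non-empty subfamily. So every intersection of
these open sets has Hodge type $\ge\kappa$. The Mayer--Vietoris sequences for
cohomology with compact supports are sequences of mixed Hodge structures, and they
give the same bound for the union of the open sets.
\end{proof}

\section{The proof of Theorem \ref{thm:fano}}

We need a converse to Proposition \ref{prop:window} in which any scheme structure
on $X$ is allowed. It rests on the surjectivity of \eqref{trunc}, used as in
\cite{DJ} and \cite{E1}.

\begin{lem}\label{lem:converse}
Let $1\le d\le n$, and let $\sI$ be an ideal sheaf on $\P^n$ with zero set $X$.
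Suppose that there are $\sM\in\sW_d$ and a morphism $\sM\to\sI$ which is an
isomorphism outside $X$. Then $X$ has Chevalley degree $\le d$. In particular this
holds if $\sI(-k)$ is acyclic for $0\le k\le n-d$.
\end{lem}

\begin{proof}
Let $\Lambda\not\subset X$ be a $d$-plane, and let
$j:V=\Lambda\setminus X\to\Lambda$ be the inclusion. Choose a resolution
$\pi:Y\to\Lambda$ of $X\cap\Lambda$ which is an isomorphism over $V$. We have
morphisms
\[
\sM\otimes^L\sO_\Lambda\longrightarrow\sI\cdot\sO_\Lambda\longrightarrow
R\pi_*\sO_Y(-D),
\]
which identify all three terms with $\sO_V$ over $V$. To give a morphism from
$j_!\C$ to a complex of sheaves is the same as to give its restriction to $V$.
Therefore the natural map $j_!\C\to R\pi_*\sO_Y(-D)^\an$ factors through
$(\sM\otimes^L\sO_\Lambda)^\an$, which is acyclic by Lemma \ref{lem:window}. So
\eqref{trunc} is zero for $\kappa=1$. The last assertion is the case $\sM=\sI$, by
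Lemma \ref{lem:window} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
In each case we find an ideal sheaf in $\sW_d$ with zero set $X$. Let
$0\le k\le n-d$.

(1) The divisor $-kH-(K_X+B)$ is ample. By the Kodaira vanishing theorem for log
canonical pairs \cite[Theorem 8.1]{Fu}, $H^b(X,\sO_X(-k))=0$ for $b>0$. The group
$H^0(X,\sO_X(-k))$ is $\C$ for $k=0$ and is zero otherwise. So
$\sO_{\P^n}(-k)\to\sO_X(-k)$ is an isomorphism on cohomology, and $\sI_X(-k)$ is
acyclic.

(2) Let $\sI$ be the multiplier ideal of $\Delta$. As
$n+1-k\ge d+1>\deg\Delta$, Nadel's theorem \cite[Theorem 9.4.8]{La} gives
$H^b(\P^n,\sI(-k))=0$ for $b>0$. This also holds for $b=0$, because
$X\ne\emptyset$.

(3) The minimal free resolution resolves the ideal sheaf by direct sums of
$\sO(-1),\dots,\sO(-d)$.

(4) Take a general flag $\Lambda_d\subset\dots\subset\Lambda_n$. The sections
$X_e=X\cap\Lambda_e$ are smooth, and $\sI_X\otimes^L\sO_{\Lambda_e}$ is the ideal
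sheaf of $X_e$ in $\Lambda_e$. By Lemma \ref{lem:window} and Hodge symmetry, it is
enough to show that every $X_e$ is connected and has no holomorphic forms of
positive degree. If $X_d$ is a point, then $X$ is linear and this is clear.
Otherwise suppose it known for $X_e$, of dimension $s\ge1$. By the Lefschetz
theorem, $X_{e+1}$ is connected and has no forms of degree $1,\dots,s$. Let $u$ be a
non-constant ratio of linear forms on $\Lambda_{e+1}$, with pole $\Lambda_e$ and
general numerator. If $\omega\ne0$ were a holomorphic $(s+1)$-form on $X_{e+1}$,
then $u^N\omega$ would have a simple pole along $X_e$ for some $N\ge1$, and no other
pole. Its residue would be a non-zero $s$-form on $X_e$, a contradiction.
\end{proof}

\begin{ex}
Let $X\subset\P^n$ be the locus where a skew-symmetric matrix of size $2k+1$, whose
entries are forms of degree $e$, has rank $<2k$. It is defined by $2k+1$ Pfaffians
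of degree $ke$, so \eqref{kappa} is positive only for $n\ge k(2k+1)e$. The
Buchsbaum--Eisenbud complex \cite{BE}
\[
\sO(-(2k+1)e)\to\sO(-(k+1)e)^{2k+1}\to\sO(-ke)^{2k+1}
\]
maps to the Pfaffian ideal and resolves it outside $X$. By Lemma
\ref{lem:converse} and Theorem \ref{thm:main}, $\P^n\setminus X$ has Hodge type
$\ge[n/((2k+1)e)]$, whatever the codimension of $X$ is.
\end{ex}

\begin{cor}\label{cor:index}
Let $X$ be a smooth complex projective variety of dimension $m$ with
$-K_X=(m+1-c)H$, where $H$ is very ample and $1\le c\le m$. Then
\[
h^{a,b}(X)=\begin{cases}1&\text{if }a=b,\\0&\text{if }a\ne b,\end{cases}
\qquad\text{for }0\le a<\Big[\frac{m+2c-1}{3c-1}\Big].
\]
\end{cor}

\begin{proof}
The case $a=0$ is Kodaira vanishing, so we may assume that the bound is at least
$2$. This means $m\ge4c-1$, that is, $\iota=m+1-c\ge3(m+1)/4$. Then
${\rm Pic}(X)=\Z H$ by \cite{Wi}, and two general points of $X$ lie on a conic by
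\cite{HK}. By \cite[Proposition 3.2]{IR1} the secant defect of $X$ is at least
$2\iota-m$; this chain of arguments is taken from \cite[\S3]{IR2}. So the secant
variety has dimension at most
\[
n:=2m+1-(2\iota-m)=m+2c-1,
\]
and $X$ embeds in $\P^n$ with hyperplane class $H$. Now apply Theorem
\ref{thm:fano}(1) with $d=n+1-\iota=3c-1$. It shows that
$H^*(\P^n)\to H^*(X)$ is bijective on ${\rm gr}^a_F$ for $a<[n/d]$.
\end{proof}

Ionescu and Russo \cite{IR2} observe that Hartshorne's conjecture would force $X$
to be a complete intersection when $m\ge4c-1$. The corollary does not use that
conjecture.

\begin{ex}\label{ex:nonlc}
Over any field, let $C$ be a smooth projective geometrically connected curve of
genus $\gamma\ge1$, and let $L$ be a line bundle of degree $>2\gamma-2$. On
$P=\P(\sO_C^2\oplus L^{\oplus3})$, with tautological class $\xi$, the last three
fiber coordinates $y_1,y_2,y_3$ are sections of $\xi-L$. Let $X\subset P$ be given
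by $g(y_1,y_2,y_3)=0$, where $g$ defines a smooth plane quartic. Then $X$ is
Gorenstein and smooth in codimension one, hence normal. From
$K_P=-5\xi+3L+K_C$ we find
\[
-K_X=\xi+L-K_C,
\]
which is ample. So $X$ is a singular Fano variety in the sense of \cite{BEL}, and it
maps onto $C$, with a section. Over $\C$, $H^1(X)$ contains $H^1(C)$, and the
complement of $X$ in a projective embedding never has Hodge type $\ge1$. Over
$\F_q$, $X$ has no rational point if $C$ has none.
\end{ex}

\section{Reduction modulo $p$}

It remains to prove Theorem \ref{thm:count}. We use the following well-known form
of Mazur's theorem \cite{Ma}, and include its proof for completeness.

\begin{lem}\label{lem:mazur}
Let $Y$ be smooth and projective over $\F_q$, and let $D$ be a strict normal
crossing divisor. If $\Omega^a_{Y,D}$ is acyclic for $a<\kappa$, then $q^\kappa$
divides $|(Y\setminus D)(\F_q)|$.
\end{lem}

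\begin{proof}
Let $D^{(c)}$ be the disjoint union of the $c$-fold intersections of components of
$D$, with $D^{(0)}=Y$. For a complex of sheaves $\sF$ defined functorially on
smooth $\F_q$-schemes, let $C(\sF)$ be the total complex of
\[
R\Gamma(D^{(0)},\sF)\to R\Gamma(D^{(1)},\sF)\to R\Gamma(D^{(2)},\sF)\to\cdots.
\]
Then $C(\Omega^a)=R\Gamma(Y,\Omega^a_{Y,D})$ vanishes for $a<\kappa$. The de
Rham--Witt complex has a functorial decreasing filtration
$W\Omega^\bullet=\sN^0\supset\sN^1\supset\cdots$ such that the Frobenius $\varphi$
is divisible by $p^a$ on $\sN^a$, and such that
$\sN^a/\sN^{a+1}\simeq\tau_{\le a}\Omega^\bullet$ (\cite{Ny},
\cite[\S8.1]{BMS}). By the Cartier isomorphism, the cohomology sheaves of this
quotient are $\Omega^0,\dots,\Omega^a$. Hence
$C(\sN^\kappa)\to C(W\Omega^\bullet)$ is a quasi-isomorphism, and $\varphi$ is
divisible by $p^\kappa$ on the finitely generated $W(\F_q)$-modules
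$H^bC(W\Omega^\bullet)$. If $q=p^s$, the crystalline trace formula \cite{KM} for the
$D^{(c)}$ gives
\[
|(Y\setminus D)(\F_q)|=\sum_c(-1)^c|D^{(c)}(\F_q)|
=\sum_b(-1)^b\,{\rm Tr}\big(\varphi^s\,|\,H^bC(W\Omega^\bullet)\otimes\Q\big),
\]
and each trace is divisible by $q^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
(1) Over the fraction field of $A$, choose a resolution $(Y,D)$ of $X$ which is an
isomorphism outside $X$. By Theorem \ref{thm:main}, $\Omega^a_{Y,D}$ is acyclic for
$a<\kappa$. After inverting an element $f\in A$, the pair extends to a smooth
projective scheme with a relative strict normal crossing divisor, whose complement
is $\P^n\setminus X$. By semicontinuity we may assume that $\Omega^a_{Y,D}$ stays
acyclic on all fibers. Lemma \ref{lem:mazur} gives \eqref{cong}.

The congruence holds over all finite extensions of $\F_q$, so $q^\kappa$ divides the
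reciprocal zeros and poles of the zeta function of the complement \cite{Ax}. If
$X_{\F_q}$ is smooth, purity excludes cancellation among the eigenvalues of
Frobenius, as recalled in \cite[\S1]{BEL}. So all of them are divisible by
$q^\kappa$.

(2) Fix $d\le n$. Let $M$ be the affine space over $\Z$ which parametrizes families
consisting of $\binom{n+e}{n}$ forms of degree $e$ for each $e=1,\dots,d$. Every
ideal in question is generated by an $\F_q$-point of $M$. Let $M'\subset M$ be an
integral closed subscheme which dominates $\Spec\Z$. By generic flatness, the graded
Betti numbers of the ideal are constant on a dense open subset $\Spec A\subset M'$.
If the generic ideal has a generator or a syzygy of degree $>d$, no point of
$\Spec A$ is concerned by the statement. Otherwise we embed $A$ in $\C$, and by
Theorem \ref{thm:fano}(3) and part (1) the congruence holds on a smaller dense open
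subset. By noetherian induction, the assertion is true outside finitely many closed
subschemes of $M$ which do not dominate $\Spec\Z$. These lie over finitely many
primes.
\end{proof}

\end{document}
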